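\documentclass{amsart}
\usepackage[margin=38mm,a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FP}[1]{\mathrm{FP}_{#1}}
\newcommand{\Ft}[1]{\mathrm{F}_{#1}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Stab}{Stab}

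\begin{document}

\title[Groups of type $\mathrm{FP}_\infty$ with no new $\ZZ^2$]{\boldmath Every countable group embeds in a group of type $\mathrm{FP}_\infty$ with no new $\ZZ^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We embed every countable group $G$ in a group of type $\FP\infty$ in which all finite subgroups and all copies of $\ZZ^2$ are conjugate into $G$. If $G$ is recursively presented, we also embed it in a group of type $\Ft\infty$ in which all finite subgroups and all copies of $\ZZ^3$ are conjugate into $G$. Consequently, a torsion-free group of infinite cohomological dimension can be of type $\FP\infty$ without containing $\ZZ^2$, and of type $\Ft\infty$ without containing $\ZZ^3$.
\end{abstract}

\maketitle

\section{Introduction}

A group is of type $\FP\infty$ if its trivial module $\ZZ$ has a resolution by finitely generated projective modules, and of type $\Ft\infty$ if it has a classifying space with finitely many cells in each dimension. The embedding theorems of Higman~\cite{Hig} and Leary~\cite{Lea} were recently extended to these classes. Every recursively presented group embeds in a group of type $\Ft\infty$ (OpenAI~\cite{OAI}), and every countable group embeds in a group of type $\FP\infty$ (Bartholdi and Mikhailov~\cite{BM}). Both proofs obtain finiteness from commuting copies of a universal group, so the target contains every finite group and the free abelian group $\ZZ^\infty$ of infinite rank, whatever the input. We show that higher finiteness requires none of this.

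\begin{maintheorem}\label{thm:A}
Every countable group $G$ is a malnormal subgroup of a group $E$ of type $\FP\infty$ such that every finite subgroup of $E$, and every non-cyclic finitely generated abelian subgroup of $E$, is conjugate into $G$.
\end{maintheorem}

\begin{maintheorem}\label{thm:B}
Every countable recursively presented group $G$ is a subgroup of a group $E$ of type $\Ft\infty$ such that every finite subgroup of $E$, and every subgroup of $E$ isomorphic to $\ZZ^3$, is conjugate into $G$.
\end{maintheorem}

\begin{maincorollary}\label{cor:C}
Among torsion-free groups of infinite cohomological dimension, there is one of type $\FP\infty$ that does not contain $\ZZ^2$, and one of type $\Ft\infty$ that does not contain $\ZZ^3$.
\end{maincorollary}

The first torsion-free group of type $\FP\infty$ and infinite dimension was Thompson's group $F$, as Brown and Geoghegan showed in 1984~\cite{BG}. Kropholler proved that there is no example in his class $\mathbf H\mathfrak F$, which includes the countable linear and soluble groups~\cite{Kro}. The dimension of $F$ is infinite because $F$ contains $\ZZ^\infty$. To our knowledge the same is true of every example in the literature, and it was open whether this is forced. Corollary~\ref{cor:C} shows that it is not. Its first group has no subgroup at all that is a direct product of two nontrivial groups.

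Our argument does not allow $\ZZ^3$ to be replaced by $\ZZ^2$ in Theorem~\ref{thm:B}. Finite presentability comes from a two-dimensional group of Sapir~\cite{Sap}, whose copies of $\ZZ^2$ we do not control.

\subsection*{The contraction criterion}
Let $\varphi$ be an endomorphism of a group $B$, and let
\begin{equation}\label{eq:res}
C_n\to\cdots\to C_0\to\ZZ\to0
\end{equation}
be an exact sequence in which the $C_i$ are free $\ZZ B$-modules of any rank. As in~\cite{BM}, a \emph{chain lift} of $\varphi$ is an augmentation-preserving chain map $\Phi\colon C_*\to C_*$ with $\Phi(bx)=\varphi(b)\Phi(x)$.

\begin{maintheorem}\label{thm:D}
Let $n\ge1$ and let $\varphi$ be injective. Suppose that there are a chain lift $\Phi$ and a subcomplex $F_*\subseteq C_*$ of finitely generated free modules such that $\Phi(F_*)\subseteq F_*$, and every element of $C_*$ is mapped into $F_*$ by some power of $\Phi$. Then
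\[
E=\langle B,t\colon t^{-1}bt=\varphi(b),\ b\in B\rangle
\]
is of type $\FP n$.
\end{maintheorem}

No finiteness is assumed of $B$, and the power of $\Phi$ may depend on the element. For instance, it is enough to number the cells of a classifying space so that $\Phi$ sends the first $i$ cells to combinations of the first $i/2$, for all large $i$.

\subsection*{Outline}
We construct such a compression geometrically. First we replace the $n$-skeleton of a classifying space for $B$ by a complex $Y$ of bounded degree, at a polynomial cost in size (Section~\ref{sec:models}). Next we hyperbolize $Y$, using pieces cut from a deep finite quotient of the Davis complex of a hyperbolic right-angled Coxeter group. The result $T$ has no short essential loops, and chains on $Y$ lift to $T$ (Section~\ref{sec:hyp}).

Over the star of each vertex $y$ of $Y$, the complex $T$ is cut by walls into many regions. We write on each region one symbol of a Reed--Solomon codeword for $y$. These symbols define a map from $T$ to the quotient of a hyperbolic building by a torsion-free group $K$ (Section~\ref{sec:codes}). A single cell sees few symbols, so the image of a large piece of $T$ has far fewer cells than the piece itself. A long path sees enough symbols to recover $y$, so the map satisfies a small cancellation condition. Killing the kernel of $\pi_1T\to B$ in $K$ therefore gives an overgroup of $B$ in which chains are compressed, with no new torsion and no new $\ZZ^2$.

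The group $K$ depends on $n$ but not on $B$. This lets us choose $B$ isomorphic to the free product of $G$ with the amalgam of all these overgroups, and Theorem~\ref{thm:D} then applies in every degree (Section~\ref{sec:proofs}).

\subsection*{Relation to earlier work}
The use of an ascending HNN extension, and the mapping cone in the proof of Theorem~\ref{thm:D}, come from~\cite{BM}. Compression takes the place of their commuting-copy relations. Control of torsion for embeddings in groups of type $\FP2$ is due to Leary~\cite{Lea}. That infinitely many relators can be homologically redundant goes back to Bestvina and Brady~\cite{BB}, and was combined with small cancellation by Brown and Leary~\cite{BL}. Our hyperbolization follows Gromov and Charney--Davis~\cite{CD}, with the Coxeter groups of Januszkiewicz and \'Swi\k{a}tkowski~\cite{JS} in place of arithmetic lattices. A computability fixed point is used to produce a self-embedding in the proof of the Boone--Higman conjecture~\cite{OAI2}, and we use one for the same purpose in Theorem~\ref{thm:B}.

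\section{Preliminaries}

\subsection{Conventions}
A \emph{length function} on a group is a symmetric subadditive function $|\cdot|$ to $\NN$ vanishing only at $1$. We write $\|g\|$ for the least length of a conjugate of $g$. In a quotient, the length of an element is the least length of a preimage. In a free product, it is the sum of the lengths of the syllables. A subgroup $B\le P$ is \emph{malnormal} if $B\cap g^{-1}Bg=1$ for all $g\in P\setminus B$.

A finite group acting on a tree without inversions fixes a vertex. A finitely generated abelian group either fixes a vertex or acts on an invariant line by translations, and in the second case the subgroup fixing the line has infinite cyclic quotient.

\subsection{Small cancellation}
We use the small cancellation theorem of Delzant and Gromov~\cite{DG}, in the form given in~\cite[Sections 4--6]{Cou}; see also~\cite[Chapters 5 and 6]{DGO}. It provides universal positive constants $\delta_0,\Delta_0,\delta_1$ and $\varrho\ge10^{10}\delta_1$ with the following property.

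Let $K$ act isometrically on a $\delta$-hyperbolic length space $\Xi$, with $\delta\le\delta_0$. Let $U\subseteq\Xi$ be strongly quasiconvex, and let $D$ be normal in $\Stab(U)$. Suppose that the $5\delta$-neighbourhoods of distinct translates of $U$ meet in sets of diameter at most $\Delta_0$, and that nontrivial elements of $D$ move every point by at least $\pi\sinh\varrho$. Form $\dot\Xi$ by attaching a hyperbolic cone of radius $\varrho$ to every translate of $U$, and put $\bar\Xi=\ncl D\backslash\dot\Xi$. Then $\bar\Xi$ is $\delta_1$-hyperbolic, the apex over $U$ has stabilizer $\Stab(U)/D$ in $K/\ncl D$, and nontrivial elements of $\ncl D$ move every point of $\Xi$ by at least $\varrho/10$ in $\dot\Xi$.

By construction, distinct apices are at least $2\varrho$ apart. Points of $\Xi$ less than $2\varrho$ apart in $\dot\Xi$ are at most $\pi\sinh\varrho$ apart in $\Xi$. Points of a cone at radius $\varrho/2$ and less than $\varrho$ apart lie over points at most $\pi\sinh\varrho$ apart in $U$.

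\begin{proposition}\label{prop:sc}
Given $\delta$ and $\lambda$ one can compute $r$, and given also $\Delta$ one can compute $R_0$ and $\kappa_0$, with the following property. Let $K$ be a torsion-free subgroup of a group acting properly and cocompactly on a proper geodesic $\delta$-hyperbolic space $\Xi$. Let $Q\le K$ act isometrically on a geodesic space $\tilde T$, and let $\iota\colon\tilde T\to\Xi$ be an equivariant $1$-Lipschitz $(\lambda,\lambda)$-quasi-isometric embedding. Write $o$ for a base point of $\tilde T$ and for its images. Suppose that
\begin{enumerate}
\item[(a)] nontrivial elements of $Q$ move every point of $\Xi$ by at least $R_0$;
\item[(b)] for $k\in K\setminus Q$, the $r$-neighbourhoods of $\iota\tilde T$ and $k\iota\tilde T$ meet in a set of diameter at most $\Delta$.
\end{enumerate}
Let $D$ be normal in $Q$, and put $B=Q/D$ and $P=K/\ncl D$. Then:
\begin{enumerate}
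\item $B$ embeds in $P$ as a malnormal subgroup;
\item finite subgroups and non-cyclic finitely generated abelian subgroups of $P$ are conjugate into $B$;
\item there is a $B$-equivariant map $p\colon P\to D\backslash\tilde T$ with $p(1)=o$ and
\begin{align*}
\dist(p(g),p(gk))&\le\kappa_0\bigl(1+\dist(o,ko)\bigr)&&(g\in P,\ k\in K),\\
\dist(p(g),p(gb))&\le\kappa_0&&(g\in P\setminus B,\ b\in B).
\end{align*}
\end{enumerate}
\end{proposition}

\begin{proof}
A neighbourhood $U$ of $\iota\tilde T$, of a radius $r-5\delta$ depending only on $\delta$ and $\lambda$, is strongly quasiconvex and uniformly quasi-isometric to $\tilde T$. Its stabilizer is $Q$: this follows from~(b) if $U$ is unbounded, and otherwise both groups are trivial. Rescale $\Xi$ so that $\delta\le\delta_0$ and $\Delta\le\Delta_0$, and choose $R_0$ so that it rescales to at least $\pi\sinh\varrho$. The theorem now applies. Geodesics in $\bar\Xi$ are understood up to an arbitrarily small additive error.

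Call the points in the image of $\Xi$ \emph{ordinary}. Every long geodesic meets ordinary points. An element of $P$ that moves an ordinary point $\bar x$ by less than $10^3\delta_1$ has a unique lift to $K$ that moves a chosen preimage $x\in\Xi$ by less than $10^3\delta_1$ in $\dot\Xi$. Hence
\begin{itemize}
\item[$(*)$] the set of such elements has cardinality bounded independently of $\bar x$, and contains no nontrivial subgroup.
\end{itemize}
Indeed, a subgroup in this set lifts to a finite subgroup of $K$.

A subgroup of $P$ with bounded orbits moves some point by at most $20\delta_1$. If that point is within $20\delta_1$ of an ordinary point, the subgroup is trivial by~$(*)$. Otherwise it moves an apex by less than $2\varrho$, and so fixes it. A subgroup fixing two apices moves the points between them by at most $20\delta_1$, so it is trivial. This proves~(1), and proves~(2) for finite subgroups and for abelian subgroups with a nontrivial elliptic element.

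Any other subgroup in~(2) contains a copy of $\ZZ^2$ fixing a point at infinity. The Busemann homomorphism $\ZZ^2\to\RR$ is smaller than $\delta_1$ in absolute value on infinitely many elements. Any finitely many of them move all sufficiently distant points of a ray by less than $10^3\delta_1$, contradicting~$(*)$.

For~(3), let $a$ be the apex fixed by $B$. A geodesic from $a$ to a point at distance at least $\varrho$ passes radius $\varrho/2$ over some point of $D\backslash U$, which we call its \emph{direction}. If two points have Gromov product at least $3\varrho/4$ at $a$, then by hyperbolicity their directions are at most $\pi\sinh\varrho$ apart. Let $p(g)$ be a point of $D\backslash\tilde T$ near the direction of $go$, chosen equivariantly and with $p(1)=o$. The first estimate follows by cutting the path from $go$ to $gko$ into short steps between ordinary points. For the second, $go$ and $gbo$ are both at distance $\varrho$ from the apex $ga\ne a$, so each has Gromov product at least $\varrho$ with $ga$.
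\end{proof}

\section{Models of bounded degree}\label{sec:models}

Fix $n\ge2$ and a countable group $A$ with a length function. Let $\cX$ be the $\Delta$-complex whose $k$-cells, for $0\le k\le n$, are all families $(a_{ij})_{0\le i<j\le k}$ of elements of $A$, called the \emph{labels} of the cell. Faces are obtained by deleting an index. For a normal subgroup $N$ of $A$ put $B=A/N$, and let $\cX_N$ consist of the cells with $a_{ij}a_{jl}\equiv a_{il}$ modulo $N$.

The labels define a cover of $\cX_N$ with vertex set $B$. A finite subcomplex of this cover of dimension less than $n$ can be coned off, by choosing an edge from each of its vertices to $1$. So the cover is $(n-1)$-connected, $\pi_1\cX_N=B$, and the cellular chains of the cover form a sequence~\eqref{eq:res}.

Let $X\supseteq X_N$ be the second barycentric subdivisions, which are simplicial complexes. A vertex $x$ of $X$ is interior to one cell of $\cX$, whose labels we call the labels of $x$. A \emph{numbering} is an injective map $\nu$ from the vertices of $X$ to the positive integers such that $\nu(x)\ge|a|$ for every label $a$ of $x$. Fix one, and let $\nu(\sigma)$ be its maximum on the vertices of a simplex $\sigma$. Join each vertex to the base point through the initial corner of its cell. An edge $e$ of $X_N$ then represents an element of $B$ of length at most $\nu(e)$.

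Give $\RR^{2n+2}$ the supremum norm, and call the first coordinate the \emph{height}. Let $\cY$ be the simplicial complex on $\ZZ^{2n+2}$ whose simplices are the sets of diameter at most $1$. Colour its vertices by their residues modulo $3$. There are
\[
d=3^{2n+2}
\]
colours, which we number from $1$ to $d$ starting with the zero residue. The vertices of a closed star have distinct colours.

Put $c=8n+8$, and let $h_0$ be a large multiple of $3$. For a vertex $x$ and a simplex $\sigma$ of $X$, put $\mu(x)=(1,\nu(x),\dots,\nu(x)^{2n+1})$, $h(\sigma)=h_0\nu(\sigma)^c$ and
\[
\Omega_\sigma=\bigcup_{\tau\subseteq\sigma}\Bigl\{\sum_{x\in\tau}a_x\mu(x)\colon a_x\ge0,\ h(\tau)\le\sum_{x\in\tau}a_x\le h(\sigma)\Bigr\}.
\]
These sets increase with $\sigma$, and each is contractible, since radial scaling retracts it to a simplex at height $h(\sigma)$. Let $Y_\sigma$ be the full subcomplex of $\cY$ on the lattice points within distance $1$ of $\Omega_\sigma$. Let $Y_N$ be the full subcomplex on the vertices of all $Y_\sigma$ with $\sigma\subseteq X_N$. If $x_0$ is the base vertex, then $\Omega_{x_0}$ is a single lattice point $y_0$ of colour $1$, which we take as base point.

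\begin{proposition}\label{prop:model}
Let $\eta>0$. If $h_0$ is large enough in terms of $n$ and $\eta$, there is a simplicial map $v\colon Y_A\to X$ with the following properties for every $N$.
\begin{enumerate}
\item $Y_N$ is connected and $v(Y_N)\subseteq X_N$.
\item There is a based cellular map $u\colon X_N\to Y_N$ such that $vu$ is homotopic to the identity, and $u(\sigma)$ lies in the full subcomplex on the points of norm at most $2h_0\nu(\sigma)^{10n+9}$.
\item Under $\rho=v_*\colon\pi_1Y_N\to B$, a closed edge path of length $\ell$ represents the conjugacy class of an element $g$ with $\|g\|\le\eta\ell$. If it is based at $y_0$, it represents an element $g$ with $|g|\le\eta\ell$.
\end{enumerate}
\end{proposition}

\begin{proof}
For each vertex $y$ of $Y_A$, choose a point $z_y$ of some $\Omega_\sigma$ within distance $1$, and let $v(y)$ be a vertex with largest coefficient in $z_y$. We claim:
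\begin{equation}\label{eq:near}
\begin{gathered}
\text{if $z\in\Omega_\sigma$ has height $h$ and $\dist(y,z)\le3\sqrt h$,}\\
\text{then $v(y)\in\sigma$ and $\nu(v(y))\le h^{1/c}$.}
\end{gathered}
\end{equation}
The points $z$ and $z_y$ together involve at most $2n+2$ vertices, all numbered at most $I=(2h)^{1/c}$. The Lagrange interpolation polynomials for these numbers have degree at most $2n+1$, and the absolute values of their coefficients sum to at most $(1+I)^{2n+1}$. Pairing them with $z-z_y$ shows that the coefficients of a vertex in $z$ and in $z_y$ differ by at most $4\sqrt h(1+I)^{2n+1}=O(h^{3/4})$. The coefficient of $v(y)$ in $z_y$ is at least $h/(2n+2)$. Since $h\ge h_0$ is large, $v(y)$ has positive coefficient in $z$, which gives~\eqref{eq:near}. In particular $v$ is simplicial, $v(Y_\sigma)\subseteq\sigma$ and $v(Y_N)\subseteq X_N$.

By contractibility there is a map from $X_N$ carrying each $\sigma$ into $\Omega_\sigma$. Multilinear interpolation maps $\RR^{2n+2}$ to $\cY$ and $\Omega_\sigma$ into $Y_\sigma$, and every vertex of $Y_\sigma$ is within one edge of a simplex meeting the image. So $Y_N$ is connected. Cellular approximation, one skeleton at a time, gives $u$ with $u(\sigma)\subseteq Y_\sigma$. Then $vu$ preserves every simplex, and~(2) follows.

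For~(3), associate to each vertex of the path a point of some $\Omega_\sigma$, $\sigma\subseteq X_N$, within distance $1$, and write $h$ for its height. If $\ell\le2\sqrt h$ at the initial vertex, the path maps into one simplex by~\eqref{eq:near}. Otherwise cut it into pieces of length between $\sqrt h/2$ and $2\sqrt h$, where $h$ is taken at the start of the piece. By~\eqref{eq:near} each piece represents an element of length at most $h^{1/c}\le\eta\sqrt h/2$.
\end{proof}

Part~(3) will make our endomorphism increase lengths.

\begin{definition}
Let $B\le P$, and let $K\to P$ be a homomorphism from a group with a length function. The \emph{weight} of a word in elements of $K$ and $B$ is the sum of $|k|$ over its letters $k\in K$ and of $2|b|$ over its letters $b\in B$. We call $P$ \emph{expanding} if, for all $g\in B$, words representing $g$ have weight at least $2|g|$, and words representing a conjugate of $g$ have weight at least $2\|g\|$.
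\end{definition}

\begin{lemma}\label{lem:expanding}
Let $\tilde Y$ be the cover of $Y_N$ defined by $\rho$. Let $p$ be a $B$-equivariant map from $P$ to its vertex set, sending $1$ to the base point, such that
\[
\dist(p(g),p(gk))\le\kappa|k|\quad(g\in P,\ k\in K),\qquad\dist(p(g),p(gb))\le\kappa\quad(g\notin B,\ b\in B).
\]
If $\eta\le1/(2\kappa)$, then $P$ is expanding. The same holds for a subgroup of $B$ in place of $B$, with $|\cdot|$ and $\|\cdot\|$ still computed in $B$.
\end{lemma}

\begin{proof}
A word representing $g$ traces a path in $P$ from $1$ to $g$. Cut it at its visits to $B$. A piece is either a letter of $B$, or is mapped by $p$ to a path of length at most $\kappa$ times its weight. By Proposition~\ref{prop:model}(3), it represents in both cases an element of length at most half its weight.

A word representing $x^{-1}gx$ traces a path from $x$ to $gx$. If this path meets $B$, a cyclic permutation of the word represents a $B$-conjugate of $g$, and the first case applies. Otherwise its image under $p$ gives a closed path in $Y_N$ in the class of $g$, of length at most $\kappa$ times the weight.
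\end{proof}

\section{Hyperbolization}\label{sec:hyp}

\subsection{A pseudomanifold with sparse walls}
Januszkiewicz and \'Swi\k{a}tkowski construct, in every dimension, a finite orientable pseudomanifold that is a flag complex with no induced $4$-cycle~\cite[Section 19]{JS}. It is a development of a simplex of groups, so it has a nondegenerate simplicial map to a simplex of the same dimension. Let $L$ be such a complex of dimension $d-1$. Its vertices are thus coloured by $1,\dots,d$, with adjacent vertices coloured differently.

Let $W$ be the right-angled Coxeter group of $L$. For a set $I$ of vertices, $W_I$ is the subgroup generated by $I$ and $r_I\colon W\to W_I$ is the retraction. The Davis complex $\Sigma$, with its cubical metric, is $\mathrm{CAT}(0)$ and Gromov hyperbolic~\cite[Chapter 12]{Dav}, and is an orientable pseudomanifold of dimension $d$.

A \emph{wall} is the fixed set of a reflection. Every wall has a colour, distinct walls of one colour are disjoint, and reflections in crossing walls commute. An \emph{$i$-region} is a component of the complement of the walls of colour $i$. The $i$-regions correspond to the cosets of $W_I$, where $I$ is the set of vertices of the other colours. Fix a simplex $\{s_1,\dots,s_d\}$ of $L$ with $s_i$ of colour $i$. Let $H_i$ be the wall of $s_i$, whose stabilizer is $W_{\St(s_i)}$, and let $o$ be the common point of $H_1,\dots,H_d$.

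\begin{lemma}\label{lem:Gamma}
For every $R$ there is a finite-index normal subgroup $\Gamma$ of $W$, contained in $[W,W]$, with the following properties. Call the $\Gamma$-translates of $H_1,\dots,H_d$ \emph{special}.
\begin{enumerate}
\item Nontrivial elements of $\Gamma$ move every point by more than $R$.
\item Special walls at distance at most $R$ coincide or cross.
\item Distinct $i$-regions at distance at most $R$ lie in distinct $\Gamma$-orbits.
\item The points lying on special walls of all $d$ colours form the orbit $\Gamma o$.
\end{enumerate}
\end{lemma}

\begin{proof}
By residual finiteness, $W$ has a fully invariant subgroup $\Gamma\le[W,W]$ of finite index with no nontrivial element of word length at most $4R'$, for any given $R'$. The retractions $r_I$ descend to $W/\Gamma$. If $w\in W_IW_J\Gamma$, then
\[
w\equiv r_I(w)\,r_{I\cap J}(w)^{-1}\,r_J(w)\pmod\Gamma.
\]
When $w$ has length at most $R'$ this is an equality, so $w\in W_IW_J$. For large $R'$ we get~(1) from normality, (3) from the case $I=J$, and~(2) from the case $I=\St(s_i)$, $J=\St(s_j)$.

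A point as in~(4) has the form $wo$ with every $wH_i$ special. The image of $w$ in $W/\Gamma$ is then fixed by each $r_{\St(s_i)}$, hence by their composite $r_{\{s_1,\dots,s_d\}}$. So $wo\in\Gamma o$.
\end{proof}

Since $\Gamma\le[W,W]$, the quotient $\Gamma\backslash\Sigma$ is orientable, and the image of each $H_i$ is embedded and two-sided. Map a collar of that image once around $\RR/\ZZ$, sending the wall to $0$, and send everything else to $1/2$. Together these maps give $\Gamma\backslash\Sigma\to(\RR/\ZZ)^d$, which has degree one by Lemma~\ref{lem:Gamma}(4), for a suitable orientation. In particular $\Gamma\to\ZZ^d$ is onto. Let $\Gamma_0$ be its kernel and put $\hat\Sigma=\Gamma_0\backslash\Sigma$. We obtain a proper map
\[
f\colon\hat\Sigma\to\RR^d,\qquad f(o)=(1,0,\dots,0),
\]
which we also regard as a map on $\Sigma$. Its $i$-th coordinate is an integer exactly on the special walls of colour $i$, and each point of $\ZZ^d$ has one preimage in $\hat\Sigma$.

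\subsection{The fibre product}
Let $Y$ be a connected subcomplex of $\cY$ containing $y_0$. Realize it as the set of functions $\xi$ from its vertices to $[0,1]$ that have maximum $1$ and are supported on a simplex. This is a cube complex, the cubical subdivision of $Y$. Define $\chi\colon Y\to[0,1]^d$ by letting $\chi_i(\xi)$ be the value of $\xi$ at the vertex of colour $i$ in $\supp\xi$, or $0$ if there is none. The map $\chi$ is cubical, and is injective on the closed star of every vertex of $\cY$. Let $T=T(Y)$ be the component of $(y_0,o)$ in
\[
\{(\xi,x)\in Y\times\hat\Sigma\colon\chi(\xi)=f(x)\},
\]
with the path metric induced from $\hat\Sigma$. Let $\tilde T$ be its universal cover, and put $Q=\pi_1T$.

\begin{lemma}\label{lem:transfer}
There is an augmentation-preserving chain map $s\colon C_*(Y)\to C_*(T)$ that sends each cube to a chain lying over it. The map $Q\to\pi_1Y$ is onto.
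\end{lemma}

\begin{proof}
For a cube $e$ of $\RR^d$, the set $f^{-1}(e)$ is a compact pseudomanifold with boundary, of the same dimension as $e$. The walls have mutually compatible collars, so $f^{-1}(e)$ is oriented by $\hat\Sigma$ and the normal directions of $e$, and its fundamental chain $s(e)$ satisfies $\partial s(e)=s(\partial e)$. For a vertex, $s(e)$ is a single point. Pull these chains back to the fibre product.

For an edge $e$, the chain $s(e)$ connects the points over its ends. Hence the points over all vertices of the cube complex $Y$ lie in $T$, and edge loops lift to $T$ up to homotopy. Discard the parts of the chains that lie in other components.
\end{proof}

The complex $T$ need not be nonpositively curved, but its defects are far apart.

\begin{lemma}\label{lem:sheets}
Let $z\in\Sigma$ and $R\ge2(10d)^{d+1}\ell$. There is an open ball $O$ about $z$, of radius between $10d\ell$ and $(10d)^{d+1}\ell$, with the following property. For every subcomplex $Y'$ of $\cY$, each component of $\{(\xi,x)\in Y'\times O\colon\chi(\xi)=f(x)\}$, called a \emph{sheet}, satisfies:
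\begin{enumerate}
\item it maps homeomorphically onto a subset of $O$ that is star-shaped about the image of a point $(\xi_0,x_0)$, its \emph{centre};
\item $\supp\xi_0\subseteq\supp\xi$ for all its points $(\xi,x)$, so at most one vertex of each colour occurs in these supports;
\item any two of its points over points $a,b$ within $\ell$ of $z$ are joined in it by a path of length at most $(2d+1)\dist(a,b)$.
\end{enumerate}
If $Y'$ lies in the closed star of a vertex, there is at most one sheet.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:Gamma}(2), the special walls meeting the ball of radius $R/2$ cross pairwise, so there are at most $d$ of them. Hence for some $\ell'=(10d)^k\ell$ with $0\le k\le d$, the balls of radii $\ell'$ and $10d\ell'$ meet the same special walls. Let $O$ be the larger ball.

An \emph{orthant} is an intersection of sets, one for each of these walls, each being the wall itself or one of its closed sides. Orthants are convex. Replacing a point by the midpoint between it and its reflection in one of the walls does not increase its distance to the others, and preserves their sides. So
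\begin{equation}\label{eq:corner}
\dist\Bigl(x,\bigcap_jH'_j\Bigr)\le\sum_j\dist(x,H'_j)
\end{equation}
for every subfamily $(H'_j)$. In particular the walls have a common point $x_0\in O$, which lies in every orthant.

The set $f(O)$ lies in the open star of the cube $e$ of $\RR^d$ whose interior contains $f(x_0)$. The preimage of this star in $Y'$ is the disjoint union of the open stars of the cubes over $e$. On each of these $\chi$ is injective, and the corresponding part of the fibre product is the intersection of $O$ with a union of orthants. This gives (1), (2) and the last assertion.

For~(3), apply the midpoint procedure to $a$ and the walls that meet the segment $[a,b]$. The resulting point $a'$ lies in the smallest orthants containing $a$ and $b$, and $\dist(a,a')\le d\cdot\dist(a,b)$ as in~\eqref{eq:corner}. Use the path through $a'$.
\end{proof}

\begin{lemma}\label{lem:qi}
There is $\lambda$, depending only on $L$, such that for large $R$ and every $Y$, the map $\tilde T\to\Sigma$ is an injective $(\lambda,\lambda)$-quasi-isometric embedding. In particular $Q\to\Gamma_0$ is injective.
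\end{lemma}

\begin{proof}
Sheets are simply connected, so those in $T$ lift to $\tilde T$. By Lemma~\ref{lem:sheets}, geodesics of $\tilde T$ of length at most $\ell$ map to $(2d+1)$-bilipschitz paths. For $\ell$ large in terms of $L$, local quasi-geodesics with these constants in the hyperbolic space $\Sigma$ are global $(\lambda,\lambda)$-quasi-geodesics. Taking also $\ell>\lambda^2$ gives injectivity.
\end{proof}

\section{Codes and buildings}\label{sec:codes}

Let $C$ be the group $\NN$ under binary addition without carry. For $q$ a power of $2$, let $C_q=\{0,\dots,q-1\}$ be its subgroup of order $q$. Let $W'$ be the graph product over $L$ of copies of $\ZZ/2\times C$, and let $\Sigma'$ be the Davis realization of its right-angled building~\cite[Chapter 18]{Dav}. It is $\mathrm{CAT}(0)$, and the projection $W'\to W$ induces a $1$-Lipschitz map $\Sigma'\to\Sigma$. Using $C_q$ in place of $C$ gives a subgroup $W'_q$, which acts properly and cocompactly on a convex subcomplex $\Sigma'_q$.

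The spaces $\Sigma'$ and $\Sigma'_q$ are $\delta$-hyperbolic for some $\delta$ depending only on $L$. Indeed, hyperbolicity is expressed by the inequality
\[
\dist(z,x)\le\max\{\dist(z,a)-\dist(a,x),\ \dist(z,b)-\dist(b,x)\}+\mathrm{const}
\]
for $x\in[a,b]$. It passes from $\Sigma$ to $\Sigma'$ by the retraction onto an apartment containing $[a,b]$, centred at a chamber containing $x$.

Let $K\le W'$ consist of the elements that project into $\Gamma_0$ and in which the $C$-coordinates of the letters of each colour sum to zero. Point stabilizers in $W'$ inject into $W/[W,W]\times C^d$. So $K$ acts freely on $\Sigma'$ and is torsion-free, and
\[
\Theta:=K\backslash\Sigma'=(\hat\Sigma\times C^d)/{\sim},
\]
where $\sim$ forgets the $i$-th coordinate in $C^d$ over the walls of colour $i$. Give $K$ the word length of $W'$ with respect to the union of the vertex groups. Let $\Theta_q$ be the image of $f^{-1}([0,1]^d)\times C_q^d$. These are finite subcomplexes with $O(q^d)$ cells. They lie within a bounded distance of the base point, since all the copies of $\hat\Sigma$ meet over $o$.

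Fix $m\ge3$. List the points of $\ZZ^{2n+2}$ and of $\NN^m$ by increasing norm. This gives an injection $y\mapsto\psi_y$ from the vertices of $\cY$ to the polynomials of degree less than $m$ with coefficients in $\NN$. Number the $\Gamma$-orbits of regions by distinct positive integers $\omega$. There are finitely many of them, so
\begin{equation}\label{eq:small}
\psi_y(\omega)=O\bigl(1+\|y\|_\infty^{(2n+2)/m}\bigr).
\end{equation}

Define $\iota\colon T\to\Theta$ by $\iota(\xi,x)=(x,c_1,\dots,c_d)$ as follows. If $x$ lies on a wall of colour $i$, then $c_i$ is immaterial. Otherwise $x$ lies in an $i$-region, numbered $\omega$. Then $\chi_i(\xi)=f_i(x)\ne0$, so $\supp\xi$ has a vertex $y$ of colour $i$, and we put $c_i=\psi_y(\omega)$. This coordinate is locally constant wherever it matters, so $\iota$ is continuous and maps cells isometrically.

We also write $\iota$ for the lift $\tilde T\to\Sigma'$. Its composite with $\Sigma'\to\Sigma$ is the map of Lemma~\ref{lem:qi}. Hence $\iota$ is a $(\lambda,\lambda)$-quasi-isometric embedding, $Q$ is a subgroup of $K$, and nontrivial elements of $Q$ move every point of $\Sigma'$ by more than $R$.

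\begin{lemma}\label{lem:overlap}
For every $r$ there is $\Delta$, depending only on $L$, $m$ and $r$, such that the following holds for large $R$ and every $Y$. If $k\in K\setminus Q$, the $r$-neighbourhoods of $\iota\tilde T$ and $k\iota\tilde T$ meet in a set of diameter at most $\Delta$.
\end{lemma}

\begin{proof}
In this proof, \emph{bounded} means bounded in terms of $L$, $m$ and $r$. We take $R$ large enough for Lemmas~\ref{lem:Gamma} and~\ref{lem:sheets} to apply at all the bounded scales that occur.

Suppose that the intersection has diameter greater than a suitable bounded $\Delta$. By the stability of quasi-geodesics, there are a bounded $r_1$ and geodesics $\gamma,\gamma'$ in $\tilde T$ of bounded length with the following two properties. The endpoints of $k\iota\gamma'$ are within $r_1$ of those of $\iota\gamma$. The $r_1$-balls in $\Sigma$ about the images of the endpoints of $\gamma$ are separated by $m+1$ walls of a single colour $i$.

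\emph{Decoding a vertex.} Define the walls and regions of $\Sigma'$ as the components of the preimages of those of $\Sigma$. The $i$-regions and the walls of colour $i$ are the vertices of a tree, which maps to the corresponding tree for $\Sigma$. The two $r_1$-balls in $\Sigma'$ determine disjoint subtrees. The segment between these subtrees contains regions $U_1,\dots,U_m$ lying over distinct regions of $\Sigma$, and both $\iota\gamma$ and $k\iota\gamma'$ visit every $U_j$. The numbers $\omega_j$ of these regions are distinct, by Lemma~\ref{lem:Gamma}(3).

Each of $\gamma,\gamma'$ lies in a sheet, so it involves a unique vertex of colour $i$. Call these vertices $y$ and $y'$. The number $\omega$ and the coordinate $c_i$ are $K$-invariant and constant on $U_j$. Therefore $\psi_y(\omega_j)=\psi_{y'}(\omega_j)$ for $j=1,\dots,m$, and so $y=y'$.

\emph{Matching the projections.} Let $a,a'\in\tilde T$ be the centres of the two sheets. By Lemma~\ref{lem:sheets}(2), both lie over the closed star $Y'$ of $y$ in $Y$. The projections of $\iota a$ and $k\iota a'$ to $\Sigma$ are a bounded distance apart. Over a suitable ball containing both, $Y'$ has only one sheet. A path in that sheet lifts to a path of bounded length in $\tilde T$ from $a$ to a point $ga'$, with $g\in Q$, such that $\iota(ga')$ and $k\iota a'$ have the same projection. Since $\Gamma_0$ acts freely, $k_1=kg^{-1}$ acts trivially on $\Sigma$.

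\emph{Conclusion.} The paths $\gamma$ and $g\gamma'$ lie in one larger sheet. By Lemma~\ref{lem:sheets}(2), the formula for $\iota$ on this sheet uses at most one polynomial for each colour, and so extends to a section $\hat\Sigma\to\Theta$. Thus on this sheet $\iota$ agrees with a section $\Sigma\to\Sigma'$, which maps each $i$-region into a single $i$-region.

Choose $b\in\gamma$ and $b'\in g\gamma'$ with $\iota b$ and $k_1\iota b'$ in $U_j$. Then $b$ and $b'$ lie over the same region of $\Sigma$, so $\iota b'\in U_j$ and $k_1U_j=U_j$. As $m\ge3$, it follows that $k_1$ stabilizes two distinct walls of colour $i$. The stabilizer of a wall centralizes the conjugate of $\ZZ/2\times C$ that fixes the wall. The two conjugates generate their free product, as one sees from the tree. So $k_1$ centralizes a non-elementary subgroup of some hyperbolic group $W'_q$ containing it, and has finite order. Hence $k_1=1$ and $k\in Q$.
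\end{proof}

We now fix $R$. Given $n$ and $m$, the complex $L$ determines $\delta$ and $\lambda$. Proposition~\ref{prop:sc} gives $r$, Lemma~\ref{lem:overlap} gives $\Delta$, and Proposition~\ref{prop:sc} then gives $R_0$. Take $R\ge R_0$ large enough for Lemmas~\ref{lem:qi} and~\ref{lem:overlap}. The group $K$ depends only on $n$ and $m$.

\begin{proposition}\label{prop:overgroup}
There is $\eta\in(0,1/2]$, depending only on $n$ and $m$, with the following property. Let $Y=Y_N$ and $\rho$ be as in Proposition~\ref{prop:model}, let $D$ be the kernel of the surjection $Q\to\pi_1Y\to B$, and put $P=K/\ncl D$. Then $B$ embeds in $P$ as a malnormal subgroup, $P$ is expanding, and all finite subgroups and non-cyclic finitely generated abelian subgroups of $P$ are conjugate into $B$.
\end{proposition}

\begin{proof}
Let $Y'\subseteq Y$ be a finite connected subcomplex containing $y_0$. For large $q$, the group $Q'=\pi_1T(Y')$ lies in $K\cap W'_q$, and the universal cover of $T(Y')$ maps into $\Sigma'_q$. So Proposition~\ref{prop:sc} applies to
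\[
P'=(K\cap W'_q)/\ncl{D\cap Q'}
\]
and its subgroup $Q'/(D\cap Q')\le B$.

Choosing a vertex of $\supp\xi$ for each point $(\xi,x)$ of $T$ sends points at distance at most $1$ to vertices at distance at most $2$, by Lemma~\ref{lem:sheets}(2). Composing the lift of this map with that of Proposition~\ref{prop:sc}(3) gives the hypothesis of Lemma~\ref{lem:expanding}, for some $\kappa\ge1$ depending only on $n$ and $m$. Put $\eta=1/(2\kappa)$.

The group $P$ is the direct limit of the groups $P'$. Every equation in $P$ holds in some $P'$, and every finitely presented subgroup of $P$ lifts isomorphically to some $P'$. So all the assertions pass to $P$.
\end{proof}

\section{Ascending HNN extensions: proof of Theorem~\ref{thm:D}}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Put $C'_*=\ZZ E\otimes_{\ZZ B}C_*$ and $F'_*=\ZZ E\otimes_{\ZZ B}F_*$. Induction is exact, so $F'_*\subseteq C'_*$, $H_0(C'_*)=\ZZ[E/B]$, and $H_i(C'_*)=0$ for $0<i<n$. Because $bt=t\varphi(b)$, the formula
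\[
\Psi(a\otimes x)=at\otimes\Phi(x)
\]
defines a $\ZZ E$-linear chain endomorphism of $C'_*$. It preserves $F'_*$ and induces $gB\mapsto gtB$ on $H_0$. There $1-\Psi$ is the boundary map of the Bass--Serre tree, so it is injective with cokernel $\ZZ$. Hence the mapping cone of $1-\Psi$ on $C'_*$ has $H_0=\ZZ$ and $H_i=0$ for $0<i<n$.

On $C'_*/F'_*$ the map $\Psi$ is locally nilpotent, so $1-\Psi$ has the inverse $\sum_{k\ge0}\Psi^k$ and its cone is acyclic. The cone of $1-\Psi$ on $F'_*$ therefore has the same homology as the cone on $C'_*$. It consists of finitely generated free $\ZZ E$-modules, so $E$ is of type $\FP n$.
\end{proof}

\section{Proofs of Theorem~\ref{thm:A}, Theorem~\ref{thm:B} and Corollary~\ref{cor:C}}\label{sec:proofs}

For each $n\ge2$, let $K_n$ be the group $K$ of Section~\ref{sec:codes} for
\begin{equation}\label{eq:m}
m=2dn^2(10n+9)(2n+2).
\end{equation}
Let $K_0$ be a countable free group mapping onto $G$, with its word length, and put
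\[
A=K_0*K_2*K_3*\cdots.
\]

For each $n$ we choose a numbering. Subdivide $\Theta$ barycentrically and choose a lift to $\Sigma'$ of each vertex, the base point lifting to $o$. Each oriented edge then determines an element of $K_n$, and each simplex of dimension at most $n$ determines a cell of $\cX$ that lies in every $\cX_N$. This defines a cellular map
\begin{equation}\label{eq:classify}
\Theta^{(n)}\to\cX_N
\end{equation}
inducing the natural map $K_n\to A/N$.

Let $S_q\subseteq K_n$ be the set of labels of the edges of $\Theta_q$. It has $O(q^d)$ elements. Choosing the lifts close to $o$ makes their lengths bounded independently of $q$. There are $O(q^{dn^2})$ vertices of $X$ all of whose labels lie in $S_q$. Number these, in order of increasing $q$, by consecutive large odd integers, and number all other vertices by sufficiently large even integers. Then
\begin{equation}\label{eq:numbering}
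\nu(x)=O(q^{dn^2})\quad\text{whenever all labels of $x$ lie in $S_q$.}
\end{equation}
Finally choose $\eta$ by Proposition~\ref{prop:overgroup}, and $h_0$ and $v$ by Proposition~\ref{prop:model}. None of these choices involves $N$.

Given $N$, write $Q_n$, $\rho_n\colon Q_n\to B$ and $P_n$ for the objects of Proposition~\ref{prop:overgroup} in degree $n$. Let $B^+$ be the free product of $G$ with the amalgam of all the $P_n$ over $B$. It is a quotient $A/N^+$ of $A$. Write $\varphi\colon B\to B^+$ for the inclusion of the amalgamated subgroup.

\begin{lemma}\label{lem:double}
For every $g\in B$ we have $\|\varphi(g)\|\ge2\|g\|$.
\end{lemma}

\begin{proof}
Take a word in the $K_n$ representing a conjugate of $\varphi(g)$. Deleting the letters of $K_0$ preserves this property. Allow letters of $B$ as well, and cut the word cyclically into as few blocks as possible, each using $B$ and only one $K_n$. If there are at least two blocks, then some block represents an element of $B$, by the normal form theorem. Since $P_n$ is expanding, replacing this block by a letter of $B$ does not increase the weight.

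We arrive at a word in a single $P_n$. By the conjugacy theorem for amalgams, it is conjugate in $P_n$ to some $g_1\in B$, and there is a sequence $g_1,\dots,g_k=g$ in $B$ whose consecutive terms are conjugate in a factor. All the factors are expanding, so the weight is at least $2\|g_1\|\ge\dots\ge2\|g_k\|$.
\end{proof}

\begin{proposition}\label{prop:fixed}
Suppose that $N^+=N$, so that $\varphi$ is an injective endomorphism of $B$. Then the ascending HNN extension $E$ of $B$ along $\varphi$ contains $G$ and is of type $\FP\infty$. Its finite subgroups and its non-cyclic finitely generated abelian subgroups are conjugate into $G$.
\end{proposition}

\begin{proof}
\emph{Finiteness.} Fix $n\ge2$, and let $C_*$ be the cellular chain complex of the universal cover of $\cX_N$. Let $\tilde Y$ and $\bar T$ be the covers of $Y_N$ and $T(Y_N)$ with deck group $B$. Suppressing subdivision maps, define $\Phi$ in degrees at most $n$ as the composite
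\[
C_*\xrightarrow{\ u\ }C_*(\tilde Y)\xrightarrow{\ s\ }C_*(\bar T)\longrightarrow C_*.
\]
The first two maps are $\ZZ B$-linear, by Proposition~\ref{prop:model}(2) and Lemma~\ref{lem:transfer}. The last is a lift of $\iota$ followed by~\eqref{eq:classify}. On fundamental groups this composite induces $Q_n\le K_n\to A/N^+$, which is $\varphi\rho_n$ by the definition of $B^+$. So the lift exists and is $\varphi$-semilinear, and $\Phi$ is a chain lift of $\varphi$.

Let $F^q_*\subseteq C_*$ be spanned by the lifts of the cells with labels in $S_q$. It is a subcomplex of finitely generated free modules, and $\Phi(C_*)\subseteq\bigcup_qF^q_*$. By~\eqref{eq:numbering} and Proposition~\ref{prop:model}(2), the chains in $u(F^q_*)$ involve only lattice points of norm $O(q^{dn^2(10n+9)})$. By~\eqref{eq:small} and~\eqref{eq:m}, the symbols of these points are $O(q^{1/2})$. Hence there is $q_0$ with
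\[
\Phi(F^q_*)\subseteq F^{q/2}_*\qquad(q\ge q_0).
\]
Theorem~\ref{thm:D}, applied to $F^{q_0}_*$, shows that $E$ is of type $\FP n$. As $n$ is arbitrary, $E$ is of type $\FP\infty$~\cite[VIII.4.5]{Bro}.

\emph{Subgroups of $B$.} Let $H\le B$ be nontrivial, and either finite or non-cyclic, finitely generated and abelian. Consider the Bass--Serre tree of $B=B^+$. The pointwise stabilizer of a line is trivial, since the line contains an edge with trivial stabilizer or passes through a vertex of type $P_n$, in which $B$ is malnormal. So $H$ fixes a vertex. By Proposition~\ref{prop:overgroup}, it is conjugate into $G$ or conjugate to $\varphi(H')$ for some $H'\le B$.

In the second case $H'$ is conjugate to $H$ in $E$. By Lemma~\ref{lem:double}, the minimum of $\|\cdot\|$ on $H'\setminus\{1\}$ is at most half its minimum on $H\setminus\{1\}$. These are positive integers, so after finitely many steps we reach the first case.

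\emph{Subgroups of $E$.} A finitely generated subgroup of the kernel of the map $E\to\ZZ$ counting the letter $t$ is conjugate into $B$. A non-cyclic abelian subgroup outside this kernel contains a nontrivial element $g$ of the kernel and an element $x$ of degree $k>0$. After conjugating by a power of $t$, we have $g\in B$ and $x=t^kb$ with $b\in B$. Then $b^{-1}\varphi^k(g)b=g$, contradicting Lemma~\ref{lem:double}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The subgroup $N^+$ is normally generated by the kernel of $K_0\to G$ and the elements
\begin{equation}\label{eq:relators}
\gamma^{-1}\gamma'\qquad\bigl(\gamma\in Q_n\le K_n,\quad\gamma'\in Q_{n'}\le K_{n'},\quad\rho_n(\gamma)=\rho_{n'}(\gamma')\bigr).
\end{equation}
The complexes $T(Y_N)$ increase with $N$, and the maps $\iota$ and $v$ do not depend on $N$. The presence of an element in~\eqref{eq:relators} is witnessed by finitely many elements of $N$. So $N\mapsto N^+$ preserves inclusions and increasing unions, and the union $N$ of $1\le1^+\le1^{++}\le\cdots$ satisfies $N^+=N$. Proposition~\ref{prop:fixed} gives everything except malnormality.

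Both $G$ and $\varphi(B)$ are malnormal in $B$, and they lie in different free factors. Let $x\in E$ satisfy $G\cap x^{-1}Gx\ne1$, and write $x=t^ibt^{-j}$ with $b\in B$, $i,j\ge0$ and $i+j$ minimal. Then $b^{-1}\varphi^i(G)b\cap\varphi^j(G)\ne1$. If $i,j\ge1$, then $b\in\varphi(B)$, contrary to minimality. If exactly one of $i,j$ is zero, the intersection is trivial. So $x=b\in G$.
\end{proof}

\subsection{Homotopical finiteness}
To make $E$ finitely presented, we add one more factor to the amalgam. We use the following result.

\begin{theorem}[Sapir~{\cite[Theorem 1.1]{Sap}}]\label{thm:Sapir}
A finitely generated group with a recursive aspherical presentation embeds in a group with a finite aspherical presentation.
\end{theorem}

The target has cohomological dimension at most $2$, so it is torsion-free and does not contain $\ZZ^3$.

In this subsection $\cY$ is the complex for $n=2$. Let $\alpha$ range over the pairs of colours, and $J$ over the triples of colours that occur on a triangle of $\cY$. The triangles with colours $J$ are disjoint, and every edge with colours $\alpha\subset J$ lies in one of them. Every $\alpha$ lies in some $J$.

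Let $Z_\alpha$ be a free group of rank two. Assign computably to the edges with colours $\alpha$, each oriented once, distinct words in $Z_\alpha$ that satisfy $C'(1/12)$, are not proper powers, and freely generate a subgroup. For a full subcomplex $Y$ of $\cY$, let $H_J(Y)$ be the quotient of $\ast_{\alpha\subset J}Z_\alpha$ by the boundary words of the triangles of $Y$ with colours $J$. This is a $C'(1/6)$ presentation without proper powers, so it is aspherical. The group is a direct limit of torsion-free hyperbolic groups, so it does not contain $\ZZ^2$.

\begin{lemma}\label{lem:universal}
There is a finitely presented torsion-free group $S$, not containing $\ZZ^3$, such that an embedding $H_J(Y)\to S$ can be computed from any program that enumerates the vertices of $Y$.
\end{lemma}

\begin{proof}
The free product of the groups $H_J(Y)$, over all programs and all $J$, has a recursively enumerable aspherical presentation. To make the set of relators decidable, add generators $z_1,z_2,\dots$ with relators $z_k$, and multiply the relator found at step $k$ by $z_k$. Apply the two-generator embedding of Higman, Neumann and Neumann~\cite[IV.3.1]{LS}. It takes a free product with a free group, forms an HNN extension along free subgroups, and eliminates generators. So it is effective and preserves asphericity. Now apply Theorem~\ref{thm:Sapir}, once.
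\end{proof}

For each $J$ take a copy $S_J$ of $S$ and a finitely generated free group mapping onto it. Let $K_1$ be the free product of these free groups, the length of an element being its number of syllables. From now on $A=K_0*K_1*K_2*\cdots$, and the numberings are chosen for this group.

\begin{proposition}\label{prop:higman}
From a program enumerating $N$ one can construct a recursively presented quotient $P_1$ of $K_1$, and an embedding $B\to P_1$, such that:
\begin{enumerate}
\item the embedding factors through a finitely presented group;
\item finite subgroups of $P_1$ and subgroups isomorphic to $\ZZ^3$ are conjugate into $B$;
\item $P_1$ is expanding.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $Y=Y_N$ and $H_J=H_J(Y)$. Through $v$, every oriented edge $e$ of $Y$ represents an element $\rho(e)\in B$. Let $M$ be the free product of $B$ with the free group on letters $t_y$, one for each vertex $y\ne y_0$, and put $t_{y_0}=1$. Send an edge $e$ from $y$ to $y'$ to $t_y^{-1}\rho(e)t_{y'}\in M$.

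By the normal form in $M$, the edges with colours $\alpha$ freely generate a subgroup $M_\alpha$. Since $Y$ is full, the edges with colours in $J$ generate a subgroup $M_J$ presented by the triangles with colours $J$. Form $M'$ by amalgamating each $Z_\alpha$ to $M$ along $M_\alpha$. The subgroup generated by $M_J$ and the $Z_\alpha$ with $\alpha\subset J$ is the corresponding amalgam of these groups, which is $H_J$. Form $P_1$ by amalgamating each $S_J$ to $M'$ along $H_J$. As $Y$ is connected and $\rho$ is onto, $P_1$ is generated by the $S_J$. The construction is effective.

(1) Let $P_0$ be the free product of the $S_J$ with the copies of each $Z_\alpha$ identified. It is finitely presented. The words assigned to the edges define a homomorphism $\pi_1Y\to P_0$, whose composite with $P_0\to P_1$ is $\rho$. By Proposition~\ref{prop:model}(2), $\rho$ has the section $u_*$.

(2) The edge groups $H_J$ and $M_\alpha$ do not contain $\ZZ^2$, and the groups $S_J$ and $Z_\alpha$ have no torsion and no $\ZZ^3$. So a subgroup as in~(2) is conjugate into $M'$, then into $M$, and then into $B$.

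(3) We construct the map of Lemma~\ref{lem:expanding}, with $\kappa=1$, in three stages. For a subgroup $H$, an \emph{$H$-step} is a pair of elements in one left coset of $H$.

Define an $M'$-equivariant retraction of sets $P_1\to M'$ as follows. For $g\notin M'$, the path from the vertex $M'$ to the vertex $gM'$ of the Bass--Serre tree begins with an edge, which is a coset of some $H_J$ in $M'$. Send $g$ to a point of that coset. This sends $S_J$-steps, and $B$-steps outside $M'$, to $H_{J'}$-steps for some $J'$.

Define $M'\to M$ in the same way. It sends $B$-steps outside $M$ to $M_\alpha$-steps. A coset of $H_J$ spans a subtree of the Bass--Serre tree of $M'$. If this subtree contains the vertex $M$, the coset is sent into a coset of $M_J$. If not, it is sent into a coset of some $M_\alpha$. So all these steps become $M_{J'}$-steps for some $J'$.

Finally, $M$ acts on the tree with vertex set $M\sqcup M/B$ in which $gt_y$ is joined to $gB$. The neighbours $bt_y$ of the vertex $B$ are the vertices of $\tilde Y$. Send each element of $M$ to the nearest of them. Right multiplication by the element assigned to an edge either leaves the image fixed or moves it along a lift of that edge. So an $M_J$-step moves the image within one simplex, and a $B$-step outside $B$ does not move it.
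\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Choose $K_0\to G$ with recursively enumerable kernel. All the choices in Sections~\ref{sec:models}--\ref{sec:codes} can be made by an algorithm from $n$. The complex $L$ and the subgroup $\Gamma$ are found by search. A hyperbolicity constant for $\Sigma$ is computable from $L$, and the remaining constants are computable from it and the universal constants of the small cancellation theorem. The groups $K_n$ with $n\ge2$ are decidable subgroups of graph products with solvable word problem. So $A$, its length function, the numberings and the maps $v$ and $\iota$ are computable.

Given a program $e$, let $N_e$ be the normal closure of the subset of $A$ that it enumerates. Define $B^+=A/N_e^+$ as before, now including the group $P_1$ of Proposition~\ref{prop:higman} in the amalgam. By that proposition and~\eqref{eq:relators}, a program enumerating $N_e^+$ can be computed from $e$. Kleene's recursion theorem gives a program $e$ that itself enumerates $N_e^+$. Thus $N_e=N_e^+$. Let $E$ be the resulting ascending HNN extension of $B=A/N_e$.

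Lemma~\ref{lem:double} still holds, because $P_1$ is expanding. The proof of Proposition~\ref{prop:fixed} shows without change that $E$ is of type $\FP\infty$. Its argument about subgroups applies to finite subgroups and copies of $\ZZ^3$, by Proposition~\ref{prop:higman}(2). Malnormality of $B$ in $P_1$ is not needed there: each vertex of type $B$ has only one neighbour of type $P_1$, so every line in the tree of the amalgam passes through a vertex of type $P_n$ with $n\ge2$.

By Proposition~\ref{prop:higman}(1), $\varphi=\beta\theta$ for homomorphisms $\theta\colon B\to P_0$ and $\beta\colon P_0\to B$, with $P_0$ finitely presented. The maps $\theta$ and $\beta$ identify the direct limit of $B$ under $\beta\theta$ with that of $P_0$ under $\theta\beta$, compatibly with the shifts. Hence
\[
E\cong\langle P_0,t\colon t^{-1}xt=\theta\beta(x),\ x\in P_0\rangle,
\]
and it suffices to impose these relations on finitely many generators. So $E$ is finitely presented, and therefore of type $\Ft\infty$~\cite[VIII.7]{Bro}.
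\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
For each $n$, the group $[W,W]$ of Section~\ref{sec:hyp} is torsion-free and hyperbolic. It is the fundamental group of an aspherical orientable pseudomanifold of dimension $3^{2n+2}$, so that is its cohomological dimension. The free product $G$ of these groups is recursively presented and torsion-free, has infinite cohomological dimension, and does not contain $\ZZ^2$. Apply Theorems~\ref{thm:A} and~\ref{thm:B} to $G$.
\end{proof}

\end{document}
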